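\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Distance differences at finitely many points]
{Determination of a Riemannian manifold from distance differences at $\frac{n(n+1)}2+2$ points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(N,g)$ be any closed Riemannian manifold of dimension $n\ge3$ and let $z_1,\dots,z_k\in N$ be receivers. A source at $x\in N$ with an unknown origin time yields the vector $(d(x,z_i)-d(x,z_1))_{i=2}^k$. We prove that for $k=\frac{n(n+1)}2+2$ and almost every position of the receivers, the unindexed set of these vectors determines $(N,g)$ among all complete Riemannian manifolds. Thus the open observation set in the theorem of Lassas and Saksala can be replaced by $k$ of its points. We also prove a version in which the sources fill only a connected open set, and show that in this version $k$ is optimal on every manifold. With $\frac{n(n+1)}2$ receivers no closed manifold is determined, even if there are sources everywhere.
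\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation of the problem}
Suppose that the travel times of waves in a body are the distances $d(x,z)$ of a Riemannian manifold $(N,g)$. A wave emitted at an unknown point $x$ at an unknown time $s$ reaches $z$ at the time $s+d(x,z)$. Comparing two arrivals removes $s$ and leaves the distance difference
\[
D_x(z,w)=d(x,z)-d(x,w).
\]
Lassas and Saksala \cite[Theorem 1.3]{LS} proved that the functions $D_x$ determine a closed manifold when $z$ and $w$ run over a set $F$ with non-empty interior. They also gave an example in which a hypersurface $F$ is not enough.

A seismic network has only finitely many stations, so one would like to know how many observation points are needed. We answer this for arbitrary smooth metrics: exactly for general source regions, and up to one receiver when the sources fill the manifold.

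\subsection{Definitions and the main results}
Throughout, $(N,g)$ is a smooth, connected, closed Riemannian manifold of dimension $n\ge3$, and
\[
m=\frac{n(n+1)}2 .
\]

\begin{definition}
For $Z=(z_1,\dots,z_k)\in N^k$ let $r_i=d(\cdot,z_i)$ and
\[
\D_Z:N\to\R^{k-1},\qquad \D_Z(x)=\big(r_i(x)-r_1(x)\big)_{i=2}^k .
\]
The \emph{distance difference data} of $M\subset N$ is the set $\D_Z(M)\subset\R^{k-1}$.
\end{definition}

The data contain no labels of the sources, no positions of the receivers and no part of the metric. We compare $(N,g,Z)$ with a second triple $(N',g',Z')$, where $(N',g')$ is smooth, connected, complete and without boundary. Its objects carry a prime. For open sets $M\subset N$ and $M'\subset N'$ our assumption is
\begin{equation}\label{data}
\D_{Z'}(M')=\D_Z(M)+b\quad\text{for some }b=(b_2,\dots,b_k)\in\R^{k-1}.
\end{equation}
The vector $b$ allows for unknown offsets in the clocks of the receivers.

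\begin{theorem}\label{main}
Let $k=m+2$. There is a set $\G\subset N^k$ of full measure with the following property. Let $Z\in\G$, let $(N',g')$ be a complete Riemannian manifold of any dimension, and let $Z'\in(N')^k$ be arbitrary. If \eqref{data} holds with $M=N$ and $M'=N'$, then there is an isometry $\Psi:N'\to N$ with $\Psi(z_i')=z_i$ for all $i$.
\end{theorem}

To treat smaller source regions we need two notions. For $j\ge2$ let
\[
\Gamma_j=\{x\in N\setminus\{z_1\};\ d(z_j,x)=d(z_j,z_1)+d(z_1,x)\}
\]
be the set of sources that are lined up with $z_1$ and $z_j$. We say that $Z$ \emph{resolves} $M$ if $\D_Z$ is injective on $M$ and, for every $x\in M$, the gradients of those $r_i$ that are smooth near $x$ affinely span $T_xN$. The latter means that $n$ differences of these functions are smooth coordinates near $x$. On a closed manifold almost every tuple of $k\ge2n+2$ points resolves the whole manifold, see Lemma \ref{generic}. Note that $m+2\ge2n+2$.

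\begin{theorem}\label{local}
Let $k=m+2$ and $Z\in\G$, and let $M\subset N$ be a connected open set that meets $\Gamma_2$. Suppose that $\dim N'=n$, that $Z'$ resolves the open set $M'\subset N'$, and that \eqref{data} holds. Then $(M,g)$ and $(M',g')$ are isometric Riemannian manifolds.
\end{theorem}

The receivers can be placed in any non-empty open set $F$, whatever the non-empty connected open set $M$ is. Indeed, take $z_2\in F$, a point $x\in M\setminus\{z_2\}$ off the cut locus of $z_2$, and $z_1\in F$ in the interior of the minimizing geodesic from $z_2$ to $x$. Then $M$ meets $\Gamma_2$, and this persists when $z_1$ and $z_2$ are moved slightly. So Theorem \ref{local} applies to a subset of $F^k$ of positive measure.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item[(i)] Let $k\le m$. For every $Z\in N^k$ there is a metric $g'$ on $N$ that has the same map $\D_Z$ as $g$ and is not isometric to $g$.
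\item[(ii)] Let $k=m+1$. For almost every $Z\in N^k$ there are a connected open set $M$ meeting $\Gamma_2$ and a metric $g'$ on $N$ such that $Z$ resolves $M$ for both metrics, the two maps $\D_Z$ agree on $M$, and $(M,g')$ is not isometric to $(M,g)$.
\end{enumerate}
\end{theorem}

Hence the number $m+2$ in Theorem \ref{local} is optimal for every $(N,g)$. In Theorem \ref{main} it can be lowered by at most one. We do not know whether $m+1$ generic receivers suffice there, nor whether the condition $M\cap\Gamma_2\ne\emptyset$ can be dropped from Theorem \ref{local}.

Theorems \ref{main} and \ref{local} are proved in Section \ref{sec:proof}, where Remark \ref{surfaces} covers surfaces. Section \ref{sec:wave} applies the result to the wave equation. Theorem \ref{sharp} is proved in Appendix \ref{sec:counter}.

\subsection{Embeddings into a finite dimensional space}
Distances to the points of a fine net embed a closed manifold in a finite dimensional space \cite{KK}. For generic $Z$ the map $\D_Z$ is an embedding as well. The difficulty is to read the metric from its image.

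At a point $x$, the image gives the unit covectors $dr_i(x)$ only up to a common translation. So we know $k$ points on an ellipsoid with an unknown centre. An ellipsoid has $m+n$ parameters, and $m+2$ points leave at least $n-2$ of them free. No pointwise argument can therefore find the metric.

We use the fact that the displacement of the centre is an exact form $du$. The function $u$ solves two Hamilton--Jacobi equations, whose linearizations define a distribution of rank two. The main step is to show that, for every metric and almost every $Z$, this distribution is bracket generating apart from degeneracies of finite order. This gives unique continuation for $du$. We start the continuation on $\Gamma_2$ and carry it across the cut loci of both manifolds.

\subsection{Earlier results and related inverse problems}

\subsubsection{Distance difference functions}
Theorem \ref{main} and Remark \ref{surfaces} contain the main theorem of \cite{LS}. By \cite[Proposition 1.2]{LS}, the data used there determine the functions $D_x|_{F\times F}$ for all $x\in N$, and it suffices to evaluate them at one tuple $Z\in\G\cap F^k$.

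The closest later work is that of Ivanov \cite{I1}. He showed that the functions $D_x|_{F\times F}$, $x\in M$, determine $(M,g)$ for arbitrary open subsets $F$ and $M$ of a complete manifold, without knowledge of $g|_F$. He also proved stability. For closed manifolds and connected $M$, Theorem \ref{local} reduces $F$ in his uniqueness theorem to $m+2$ points. We do not consider non-compact $N$ or stability. Manifolds with boundary, observed on the whole boundary, are treated in \cite{HS,I2}.

\subsubsection{Known origin times}
The corresponding problem for the distances themselves is older, see \cite{KKL}. For observations on a part of a convex boundary see \cite{PS}, for noisy data on a net in an open set see \cite{FILLN}, and for general open sets of sources and receivers see \cite{ISTU}.

\subsubsection{Methods}
We take the definition of the map $\Psi$ from \cite{LS}, and the idea of studying it as a Lipschitz map through the first variation formula from \cite{I1,I2}. The use of Poisson brackets as compatibility conditions goes back to Jacobi. Lemma \ref{criterion} rests on the Hautus form of Kalman's rank condition \cite{H}. Propagation of a zero set along bracket generating vector fields is in the spirit of Bony \cite{B}.

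\section{Proof of the main results}\label{sec:proof}

\subsection{Notations and basic facts on distance functions}
We identify vectors with covectors by the metric, and $T_xN$ with $\R^n$ by an orthonormal frame. Let $C(z)$ be the union of $\{z\}$ and the cut locus of $z$. It is a closed null set, $d(\cdot,z)$ is smooth exactly off $C(z)$, and $x\in C(z)$ if and only if $z\in C(x)$. We write
\[
I(x)=\{i;\ x\notin C(z_i)\},\qquad \xi_i(x)=\nabla r_i(x)\quad\text{for } i\in I(x).
\]
By the first variation formula, the one-sided derivative of $d(\cdot,z)$ at $x\ne z$ in the direction $v$ is
\begin{equation}\label{firstvar}
\min\{\ip\xi v;\ \xi\in\Xi\},
\end{equation}
where $\Xi$ is the set of terminal velocities of the unit speed minimizing geodesics from $z$ to $x$.

Call a set \emph{negligible} if it is closed and its $(n-1)$-dimensional Hausdorff measure is zero. In a chart, almost every line of a given direction misses such a set, and removing it does not disconnect a connected open set. We use the following known fact: the points that are conjugate to $z$ along some minimizing geodesic form a negligible set, see \cite{IT} and \cite[Section 2]{AG}. A smooth function is \emph{flat} at a point if its Taylor series vanishes there.

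If $\exp_x$ is non-singular at $v\ne0$, then near $(x,\exp_xv)$ we can solve $\exp_yv(y,z)=z$ smoothly. We call $r(y,z)=|v(y,z)|$ a \emph{branch} of the distance. We fix a countable family of branches that represents all these germs. For fixed $x$ we use the polar coordinates $z=\exp_x(-t\xi)$, where $t=r(x,z)$ and $\xi=\nabla_xr(x,z)$. The Hessian $S(\xi,t)$ of $r(\cdot,z)$ at $x$ is symmetric, $S\xi=0$, and
\begin{equation}\label{monotone}
\partial_tS\ \text{ is negative semidefinite with kernel }\R\xi .
\end{equation}
To see this, put $\theta(y)=\nabla_zr(y,z)$. Then $\partial_tr(y,z)=\ip{\theta(y)}{\theta(x)}=1-\frac12|\theta(y)-\theta(x)|^2$, so $\partial_tS=-(d\theta)^Td\theta$. As $-\theta$ is the angular part of a local inverse of $\exp_z$, the kernel of $d\theta$ is $\R\xi$.

We extend $\ip\cdot\cdot$ bilinearly to $\C^n$. The complex sphere $\Sp=\{\xi\in\C^n;\ \ip\xi\xi=1\}$ is irreducible, and the real sphere is Zariski dense in it. Let $\Q$ be the $(m+n)$-dimensional space of complex polynomials
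\[
q(\xi)=\ip{A\xi}\xi+\ip\nu\xi,\qquad A=A^T,\quad \nu=\nu(q)\in\C^n.
\]
Separating the even and odd parts shows that only $q=0$ vanishes on $\Sp$. We regard $\xi^{\otimes2}=(\xi^j\xi^l)_{j\le l}$ as a vector in $\C^m$ and call it the square of $\xi$.

\subsection{Generic receivers resolve the manifold}

\begin{lemma}\label{generic}
Let $k\ge2n+2$. Almost every $Z\in N^k$ has the following properties.
\begin{enumerate}
\item[(a)] $Z$ resolves $N$, and $z_i\notin C(z_j)$ for $i\ne j$.
\item[(b)] The set $E$ of points $x$ at which the vectors $\xi_i(x)$, $i\in I(x)$, lie in a union of two affine hyperplanes is negligible.
\item[(c)] Let $\eta$ be the terminal velocity of a unit speed minimizing geodesic from $z_1$ to a point $x\ne z_1$. If an affine function $\alpha$ on $T_xN$ satisfies
\begin{equation}\label{alpha}
\alpha(\xi_i(x))\in\{0,\,2\ip{\xi_i(x)}\eta\}\quad\text{for all }i\in I(x),
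\end{equation}
then $\alpha=0$ or $\alpha=2\ip\cdot\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be a manifold of dimension $e$. Call a family of sets $Y_s\subset N$, $s\in\Omega$, \emph{thin} if there are countably many smooth maps $f_l$, defined on open subsets of $\Omega\times\R^{n-1}$, such that every point of $Y_s$ has the form $f_l(s,w)$. Finite unions of thin families are thin. Apply Sard's theorem to the maps
\[
(s,w_1,\dots,w_k)\mapsto(f_{l_1}(s,w_1),\dots,f_{l_k}(s,w_k)).
\]
It shows that for almost every $Z$ the set $\{s;\ z_1,\dots,z_k\in Y_s\}$ is covered by countably many smooth images of manifolds of dimension $e-k$. In particular, it is empty if $e<k$. We need three thin families.

First, the cut vectors $v\in T_xN$ are covered by countably many smooth maps $v(x,w)$, $w\in\R^{n-1}$, and so the family $C(x)$ is thin. Indeed, along a radial line the Jacobian of $\exp_x$ has zeros of finite order. Thus some radial derivative of it has a simple zero at a given conjugate vector, and the implicit function theorem covers all conjugate vectors. If a cut vector $v$ is not conjugate, there is a second minimizing vector $\tilde v$ with the same end point $z$. If $\tilde v$ is conjugate, we obtain $v$ by applying a local inverse of $\exp_x$ to $\exp_x\tilde v(x,w)$. If not, then $z$ solves $r(x,z)=\tilde r(x,z)$ for two branches with different $z$-gradients, and the implicit function theorem applies again.

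Second, the sets $\{z\notin C(x);\ \nabla_xd(x,z)\in\Pi\}$, indexed by $x$ and an affine hyperplane $\Pi\subset T_xN$, form a thin family. This is clear in polar coordinates, as $\Pi$ meets the unit sphere transversally or in at most one point.

Third, the sets $\{z;\ d(x,z)-d(\tilde x,z)=c\}$, indexed by $x\ne\tilde x$ and $c\in\R$, form a thin family. Off $C(x)\cup C(\tilde x)$ the implicit function theorem applies unless the two $z$-gradients agree. In that case $\tilde x\notin C(x)$, and $z$ lies on the prolongation of the minimizing geodesic between $x$ and $\tilde x$.

Injectivity of $\D_Z$ follows with $s=(x,\tilde x,c)$, where $e=2n+1<k$. The spanning condition follows with $s=(x,\Pi)$, where $e=2n$. The rest of (a) is clear. For (b) take $s=(x,\Pi_1,\Pi_2)$, so that $e-k=3n-k\le n-2$. The set $E$ is closed, since $I(x)\subset I(y)$ for $y$ near $x$ and the hyperplanes meeting the unit sphere form a compact set.

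Consider a counterexample $s=(x,\eta,z_1,\alpha)$ to (c). If $z_1\in C(x)$, then $(x,\eta,z_1)$ is given by a cut vector and depends on $2n-1$ parameters, while $\alpha$ depends on $n+1$. Otherwise $(x,z_1)$ determines $\eta=\xi_1(x)$, and the condition $\alpha(\eta)\in\{0,2\}$ leaves $n$ parameters for $\alpha$. So $s$ runs over countably many smooth families of dimension $3n$. The zero sets of $\alpha$ and $\alpha-2\ip\cdot\eta$ are hyperplanes or empty, and hence $z_2,\dots,z_k\in Y_s$ for a thin family $Y_s$. Such tuples $Z$ form a null set, because $3n+(k-1)(n-1)<nk$.
\end{proof}

\subsection{The eikonal equations and a family of vector fields}
In the rest of Section \ref{sec:proof}, $k=m+2$. Let $\xi_1,\dots,\xi_k$ be smooth, possibly complex, vector fields on an open subset of $N$. Using their components in an orthonormal frame, define the determinants of order $m+1$
\[
H_a(y,p)=\det\Big((\xi_i(y)+p)^{\otimes2},\ \ip{\xi_i(y)}p+\tfrac12\ip pp\Big)_{i\ne a},\qquad a=1,\dots,k.
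\]
Up to sign they do not depend on the frame. Let $c_{ai}(y)$ be the cofactors of the last column at $p=0$, and put $c_{aa}=0$. Then
\begin{equation}\label{Xa}
H_a=\ip{X_a}p+O(|p|^2),\qquad X_a=\sum_ic_{ai}\xi_i,\qquad \sum_ic_{ai}\xi_i^{\otimes2}=0 .
\end{equation}
We define
\[
\Delta=\sum|\det(Y_1,\dots,Y_n)|^2,
\]
where $Y_1,\dots,Y_n$ run over the iterated Lie brackets of the fields $X_a$ of length at most $n$, the fields themselves included.

\begin{lemma}\label{inequality}
Suppose that the $\xi_i$ are real unit vector fields, $u$ is a smooth function, and $h$ is a field of symmetric matrices with $\ip{h(\xi_i+du)}{\xi_i+du}=1$ for all $i$. Then
\begin{equation}\label{key}
\Delta\,|du|\le C|du|^2 .
\end{equation}
Locally, $C$ depends only on $g$ and on bounds for $|du|$ and for finitely many derivatives of the $\xi_i$.
\end{lemma}

\begin{proof}
For $p=du$ the last column in $H_a$ has the entries $\frac12\ip{(I-h)(\xi_i+p)}{\xi_i+p}$, so it is a combination of the other columns. Thus every $H_a$ vanishes on the graph of $du$. The graph is Lagrangian, so all iterated Poisson brackets of the $H_a$ vanish on it too. The Poisson bracket of $\ip Xp+O(|p|^2)$ and $\ip Yp+O(|p|^2)$ is $\pm\ip{[X,Y]}p+O(|p|^2)$. Hence $|\ip Y{du}|\le C|du|^2$ for every bracket $Y$ that occurs in $\Delta$. Cramer's rule gives \eqref{key}.
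\end{proof}

The brackets are easy to compute at points where the $\xi_i$ impose dependent conditions on $\Q$. Fix $x$, write $\xi_i=\xi_i(x)$, and suppose that the covariant derivatives $S_i=\nabla\xi_i(x)$ are symmetric. Suppose that $\lambda\in\C^k$ satisfies $\sum_i\lambda_iq(\xi_i)=0$ for all $q\in\Q$. Put
\[
K=\{q\in\Q;\ q(\xi_1)=\dots=q(\xi_k)=0\},\qquad W(q)=\sum_i\lambda_iS_i\nabla q(\xi_i).
\]

\begin{lemma}\label{criterion}
We have $\Delta(x)\ne0$ provided that
\begin{equation}\label{hautus}
W(q)\text{ and }\nu(q)\text{ are linearly independent for all }q\in K\setminus\{0\}.
\end{equation}
\end{lemma}

\begin{proof}
Use a frame whose covariant derivative vanishes at $x$. No non-zero $q\in K$ has $\nu(q)=0$, so the squares of the $\xi_i$ span $\C^m$. The linear relations among them form a plane. The vectors $c_a=(c_{ai}(x))_i$ span this plane: if the squares with $i\ne a,a'$ form a basis, then $c_a$ and $c_{a'}$ are independent. Write $\lambda=\sum_a\kappa_ac_a$ and set
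\[
X=\sum_a\kappa_aX_a=\sum_i\lambda_i(y)\xi_i(y),\qquad\lambda_i(y)=\sum_a\kappa_ac_{ai}(y).
\]
By \eqref{Xa}, every $q\in\Q$ satisfies $\ip{X(y)}{\nu(q)}=\sum_i\lambda_i(y)q(\xi_i(y))$. Thus $X(x)=0$. Let $L=\nabla X(x)$. Differentiating the identity at $x$ gives
\[
L^T\nu(q)=W(q)\quad\text{for }q\in K.
\]

For any vector field $Y$ we have $[X,Y](x)=-LY(x)$. So the span at $x$ of the brackets of length at most $n$ contains the span of the vectors $L^jX_a(x)$, $0\le j\le n-1$. The latter is $L$-invariant by the Cayley--Hamilton theorem. If it is a proper subspace, its annihilator contains an eigenvector $\nu$ of $L^T$. Since $\ip{X_a(x)}\nu=0$ for all $a$, the vector $(\ip\nu{\xi_i})_i$ annihilates all relations among the squares. Hence there is a symmetric $A$ with $\ip{A\xi_i}{\xi_i}=-\ip\nu{\xi_i}$ for all $i$. This gives $q\in K\setminus\{0\}$ with $\nu(q)=\nu$ and $W(q)\in\C\nu$, contrary to \eqref{hautus}.
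\end{proof}

\subsection{The function $\Delta$ is nowhere flat}
Choose branches $r^1,\dots,r^k$ and let $\Delta(y,Z)$ be the function associated with the fields $\xi_i(y)=\nabla_yr^i(y,z_i)$. It is smooth in $(y,Z)$.

\begin{proposition}\label{nonflatZ}
For every $x$, the function $\Delta(x,\cdot)$ is nowhere flat.
\end{proposition}

The directions $\xi_i(x)$ move only in small open sets, and the metric need not be analytic. We pass to Zariski closures in order to reach a configuration where Lemma \ref{criterion} applies.

\begin{proof}
Fix $(x,Z)$ in the domain of $\Delta$. Fix also normal coordinates at $x$ and an orthonormal frame whose covariant derivative vanishes at $x$. The proof has four steps.

\medskip
\noindent\textit{Step 1. Zariski closures.}
Let $J_i(z)$ be the $n$-jet at $x$ of the components of $\nabla r^i(\cdot,z)$. Its terms of order zero and one are $\xi$ and $S$. The complex polynomials $f$ for which $f\circ J_i$ is flat at $z_i$ form a prime ideal, because a ring of formal power series is an integral domain. Let $V_i$ be the irreducible complex variety defined by this ideal. On $V_i$ we have $\xi\in\Sp$, $S=S^T$ and $S\xi=0$.

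The projection $\pi:V_i\to\Sp$, $J\mapsto\xi$, is dominant. Indeed, $z\mapsto\xi$ is a submersion to the real sphere. If a polynomial $f(\xi)$ is flat as a function of $z$, then $f$ is flat at a point of that sphere, and by analyticity it vanishes on $\Sp$.

Each determinant in $\Delta(x,\cdot)$ has the form $P(J_1,\dots,J_k)$ with a polynomial $P$. Taylor expansion embeds $\C[V_i]$ in a ring of formal power series. Hence it embeds $\C[V_1]\otimes\dots\otimes\C[V_k]$ in the ring of formal power series in all $nk$ variables. If $\Delta(x,\cdot)$ were flat at $Z$, then so would be each of these real determinants, and each $P$ would vanish on $V_1\times\dots\times V_k$. It therefore suffices to find complex vector fields with jets in $V_1,\dots,V_k$ for which $\Delta(x)\ne0$.

\medskip
\noindent\textit{Step 2. Radial variations.}
Define the irreducible variety $\widehat V_i$ in the same way from the map $(J_i,\partial_tJ_i)$, where $(\xi,t)$ are the polar coordinates of $z$. It projects dominantly to $V_i$. Derivatives of flat functions are flat, and $\partial_t\xi=0$. So for $(J,\dot J)\in\widehat V_i$ the vector $\dot J$ is tangent to $V_i$ at $J$, and $d\pi(\dot J)=0$.

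Consider the following two conditions: $J$ is a smooth point of $V_i$ at which $\pi$ is a submersion, and the $S$-component of $\dot J$ has rank at least $n-1$. Each defines a non-empty Zariski open subset of $\widehat V_i$, the first by generic smoothness and the second by \eqref{monotone}. The image of their intersection contains a non-empty Zariski open subset of $\Sp$. Choose a real unit vector $\eta$ that lies in these subsets for all $i$.

We obtain holomorphic maps $(\xi,\tau)\mapsto\widetilde J_i(\xi,\tau)\in V_i$, defined near $(\eta,0)\in\Sp\times\C$, with $\pi(\widetilde J_i(\xi,\tau))=\xi$ and with the following property. If $S_i(\xi,\tau)$ is the $S$-component of $\widetilde J_i$ and
\[
T_i(\xi)=\partial_\tau S_i(\xi,0),
\]
then $T_i(\xi)$ is symmetric, $T_i(\xi)\xi=0$, and $T_i(\eta)$ is invertible on $\eta^\perp$.

\medskip
\noindent\textit{Step 3. Choice of the directions.}
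For small $\delta>0$ consider the real $(n-2)$-sphere
\[
\Sigma=\{\xi=\eta\cos\delta+w\sin\delta;\ w\in\R^n,\ |w|=1,\ w\perp\eta\}.
\]
We claim that for each $i$ the vectors $T_i(\xi)\eta$, $\xi\in\Sigma$, span $\C^n$. From $T_i(\xi)\xi=0$ we get
\[
T_i(\xi)\eta=-\tan\delta\;T_i(\xi)w,\qquad\ip{T_i(\xi)\eta}\eta=\tan^2\delta\;\ip{T_i(\xi)w}w.
\]
Divide the $\eta^\perp$-component of $T_i(\xi)\eta$ by $-\tan\delta$ and the $\eta$-component by $\tan^2\delta$. As $\delta\to0$, the result tends to $(T_i(\eta)w,\ip{T_i(\eta)w}w)$. These limits span $\eta^\perp\oplus\C$, as one sees by adding and subtracting the values at $w$ and $-w$. This proves the claim for small $\delta$, which we now fix.

As $n\ge3$, the sphere $\Sigma$ is connected, so a non-zero analytic function on it vanishes only on a null set. The space $\Q|_\Sigma$ consists of the restrictions of all polynomials of degree at most two, and its dimension is $m-1$. We can therefore choose $\xi_1,\dots,\xi_m\in\Sigma$, one after another, so that
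\begin{enumerate}
\item[(1)] any $n$ of the vectors $T_i(\xi_i)\eta$ are linearly independent;
\item[(2)] the evaluations at any $m-1$ of the points form a basis of the dual of $\Q|_\Sigma$, and any $n-1$ of the points are affinely independent.
\end{enumerate}
Then we choose real unit vectors $\xi_{m+1},\xi_{m+2}\notin\Sigma$ near $\eta$ so that
\begin{enumerate}
\item[(3)] together with any $n-1$ of $\xi_1,\dots,\xi_m$ they are affinely independent.
\end{enumerate}

By (2) there is $\lambda$ with $\sum_i\lambda_iq(\xi_i)=0$ on $\Q$, $\lambda_1,\dots,\lambda_m\ne0$ and $\lambda_{m+1}=\lambda_{m+2}=0$. Also by (2), every $q\in K$ vanishes on $\Sigma$. Hence
\begin{equation}\label{factor}
q(\xi)=(\ip\eta\xi-\cos\delta)\,\ell(\xi)+\kappa\,(\ip\xi\xi-1),
\end{equation}
where $\kappa\in\C$ and $\ell$ is an affine function vanishing at $\xi_{m+1}$ and $\xi_{m+2}$. The correspondence $q\leftrightarrow\ell$ is bijective, so $\dim K=n-1$.

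If $q\in K$ and $\nu(q)=0$, then $q$ is even and vanishes on $-\Sigma$. Then $\ell$ is a multiple of $\ip\eta\xi+\cos\delta$, and $\ell(\xi_{m+1})=0$ forces $\ell=0$. Thus $\nu(q)\ne0$ on $K\setminus\{0\}$.

\medskip
\noindent\textit{Step 4. Choice of the Hessians.}
Take the jets $\widetilde J_i(\xi_i,\tau_i)$, where $\tau=(\tau_1,\dots,\tau_m)\in\C^m$ is small and $\tau_{m+1}=\tau_{m+2}=0$. By \eqref{factor} and $S_i\xi_i=0$,
\[
W_\tau(q)=\sum_{i=1}^m\lambda_i\,\ell(\xi_i)\,S_i(\xi_i,\tau_i)\eta,\qquad q\in K.
\]
If $q\ne0$, then by (3) at least $m-(n-2)\ge n$ of the numbers $\ell(\xi_i)$ are non-zero. Property (1) persists for the vectors $\partial_\tau S_i(\xi_i,\tau_i)\eta$ when $\tau$ is small. So $\tau\mapsto W_\tau(q)\in\C^n$ is a submersion on a neighbourhood of $0$ that does not depend on $q$.

It follows that the solutions $(\tau,[q],\mu)\in\C^m\times\mathbb P(K)\times\C$ of $W_\tau(q)=\mu\,\nu(q)$ with small $\tau$ form a complex manifold of dimension $m+(n-2)+1-n=m-1$. Its projection to $\C^m$ misses some small $\tau$. For this $\tau$ condition \eqref{hautus} holds, and Lemma \ref{criterion} gives $\Delta(x)\ne0$.
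\end{proof}

\begin{lemma}\label{nonflatx}
For almost every $Z$ and all choices of branches, $\Delta(\cdot,Z)$ is nowhere flat.
\end{lemma}

\begin{proof}
By countability we may fix the branches and work in a product chart. For every finite set of partial derivatives of $\Delta$ with respect to $(x,Z)$, consider the submanifold on which they vanish and have independent differentials. By Sard's theorem, almost every $Z$ is a regular value of the projections of all these submanifolds. Fix such a $Z$ and a point $x$ with $\Delta(x,Z)=0$.

By Proposition \ref{nonflatZ}, the Taylor series of $\Delta$ at $(x,Z)$ has a first non-zero homogeneous term $P$, of degree $j\ge1$. The derivatives of $\Delta$ of order $j-1$ vanish at $(x,Z)$. Choose a maximal set of them with independent differentials there, and let $\mathcal T$ be the tangent space of the corresponding submanifold. For $v\in\mathcal T$, all derivatives of $\partial_vP$ of order $j-1$ vanish, so $\partial_vP=0$. Since $Z$ is a regular value, $\mathcal T$ and the $x$-directions together span the whole space. Hence $P$ does not vanish identically on the $x$-directions.
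\end{proof}

\subsection{The eikonal equations determine the metric}
The next lemma provides the points at which the unique continuation starts.

\begin{lemma}\label{seed}
For almost every $Z$, the following holds at a dense set of points $x\in\Gamma_2$. All $r_i$ are smooth near $x$, $\xi_1(x)=\xi_2(x)$, and \eqref{hautus} holds with $\lambda=(1,-1,0,\dots,0)$.
\end{lemma}

\begin{proof}
Fix $z_2$ and $z_1\notin C(z_2)$. Then $\Gamma_2$ is the prolongation of the minimizing geodesic from $z_2$ to $z_1$ up to the cut point of $z_2$. Fix an interior point $x$ of this arc. Both $r_1$ and $r_2$ are smooth near $x$, and $\xi_1(x)=\xi_2(x)=:\eta$. By \eqref{monotone}, $B=S_1-S_2$ is positive semidefinite with kernel $\R\eta$.

We have $W(q)=Bv$, where $v=\nabla q(\eta)=2A\eta+\nu$. The map $q\mapsto(v,\nu)$ is onto $\C^{2n}$, its kernel has dimension $m-n$, and $2q(\eta)=\ip{v+\nu}\eta$. Suppose that $q(\eta)=0$ and that $Bv$ and $\nu$ are dependent. If $Bv=0$, then $v\in\C\eta$ and $(v,\nu)$ lies in a space of dimension $n$. Otherwise $\nu=\mu Bv$ and $\ip v\eta=0$, so $(v,\nu)$ again depends on $n$ parameters. Thus these $q$ form an algebraic cone of dimension at most $m$.

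A non-zero $q$ vanishes on a subset of $\Sp$ of dimension at most $n-2$. So the tuples $(\xi_3,\dots,\xi_k)\in\Sp^m$ for which \eqref{hautus} fails lie in an algebraic set of dimension at most $m-1+m(n-2)<\dim\Sp^m$. Its real points form a null set. Hence $x$ has the required properties for almost every $(z_3,\dots,z_k)$. Apply this to the interior points of $\Gamma_2$ at rational distances from $z_1$ and use Fubini's theorem.
\end{proof}

We define $\G$ as the set of tuples that satisfy the conclusions of Lemmas \ref{generic}, \ref{nonflatx} and \ref{seed}. It has full measure. From now on $Z\in\G$.

\begin{proposition}\label{ucp}
Let $U\subset N$ be connected and open. Let $\tilde g$ be a smooth Riemannian metric and $u$ a smooth function on $U$ such that
\[
|d(r_i+u)|_{\tilde g}=1\quad\text{on }U\setminus C(z_i),\qquad i=1,\dots,k.
\]
If $du$ vanishes on a non-empty open subset of $U$, or if $U$ meets $\Gamma_2$, then $u$ is constant and $\tilde g=g$.
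\end{proposition}

\begin{proof}
Write $|\xi|^2_{\tilde g}=\ip{h\xi}\xi$ for covectors, and let $p=du$.

\medskip
\noindent\textit{Step 1.} We reduce the second case to the first. Let $x\in U\cap\Gamma_2$ be as in Lemma \ref{seed}. The polynomial
\begin{equation}\label{qy}
q_y(\xi)=\ip{h\xi}\xi+(\ip{hp}p-1)\ip\xi\xi+2\ip{hp}\xi\in\Q
\end{equation}
depends smoothly on $y$ and vanishes at every $\xi_i(y)$. Differentiate the identity $q_y(\xi_1(y))=q_y(\xi_2(y))$ at $x$. The derivatives of the coefficients cancel, and we get $W(q_x)=0$. By \eqref{hautus}, $q_x=0$, so $p(x)=0$. By Lemma \ref{criterion}, $\Delta(x)>0$. Now \eqref{key} shows that $p=0$ near $x$.

\medskip
\noindent\textit{Step 2.} Remove from $U$ the receivers and the points that are conjugate to a receiver along a minimizing geodesic. The remaining set $U_0$ is open, connected and dense in $U$. Let $x\in U_0$ lie in the closure of the interior of $\{p=0\}$. We show that $p=0$ near $x$.

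There are finitely many minimizing geodesics from $x$ to each $z_i$, and all minimizing geodesics from nearby points belong to the corresponding branches. Let $\Delta_*$ be the product of the functions $\Delta(\cdot,Z)$ over all choices of these branches. It is smooth near $x$, and by Lemma \ref{nonflatx} it is not flat at $x$. Off the cut loci each $r_i$ agrees locally with one of the branches. So Lemma \ref{inequality} and continuity give
\begin{equation}\label{keystar}
\Delta_*|p|\le C|p|^2\quad\text{near }x.
\end{equation}

Let $j$ be the order of vanishing of $\Delta_*$ at $x$. Choose a basis $e_1,\dots,e_n$ and a small coordinate parallelepiped around $x$, with edges parallel to the $e_l$, in which $\partial_{e_l}^j\Delta_*\ne0$ for all $l$. Consider a segment in it parallel to some $e_l$, with parameter $s$. If $p$ is flat along the segment at $s_0$, then $|p|=O(|s-s_0|^{j+1})$ and $\Delta_*\ge c|s-s_0|^j$ near $s_0$, with $c>0$. By \eqref{keystar}, $p$ vanishes on the segment near $s_0$. So the set of flat points is open and closed in the segment. Thus if $p$ vanishes on a subinterval, it vanishes on the whole segment.

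Start from a small parallelepiped on which $p=0$ and use the directions $e_1,\dots,e_n$ in turn. This gives $p=0$ near $x$. By connectedness $p=0$ on $U_0$, and hence on $U$.

\medskip
\noindent\textit{Step 3.} Now $\ip{(h-I)\xi_i}{\xi_i}=0$ for all $i$. On a dense set of points all $r_i$ are smooth and $\Delta\ne0$. At such a point some $X_a$ is non-zero, so some cofactor is non-zero and the squares of the $\xi_i$ span. Hence $h=I$.
\end{proof}

\subsection{Extension of a local isometry}
Assume \eqref{data} and put $b_1=0$. Since $N$ is compact, $\D_Z$ is a homeomorphism onto its image. Therefore
\[
\Psi:M'\to M,\qquad\Psi(y)=\D_Z^{-1}(\D_{Z'}(y)-b),
\]
is a continuous surjection. With $u=r_1'-r_1\circ\Psi$ we have
\begin{equation}\label{relation}
r_i'=r_i\circ\Psi+u+b_i\quad\text{on }M',\qquad i=1,\dots,k.
\end{equation}
Let $y\in M'$ and $x=\Psi(y)$. As $Z$ resolves $N$, the map $(\tilde x,s)\mapsto(r_i(\tilde x)+s)_{i\in I(x)}$ is an immersion for $\tilde x$ near $x$. Hence
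\begin{equation}\label{smoothfn}
\text{near $y$, the pair $(\Psi,u)$ is a smooth function of $(r_i')_{i\in I(x)}$.}
\end{equation}
In particular, $\Psi$ and $u$ are locally Lipschitz and have one-sided directional derivatives.

Let $G\subset M'$ be the open set of points near which $\Psi$ is a smooth isometry onto an open set and $u$ is constant. Suppose that $u$ is smooth on a connected open set $U'$ and that $\Psi$ maps $U'$ diffeomorphically onto an open set. By \eqref{relation}, the push-forwards of $g'$ and $u$ satisfy the eikonal equations of Proposition \ref{ucp}. So, for such $U'$,
\begin{equation}\label{transfer}
U'\subset G\quad\text{if $U'$ meets $G$ or $\Psi(U')$ meets $\Gamma_2$.}
\end{equation}
We know nothing about the cut loci in $N'$. The next lemma takes the place of this knowledge. We write $s_+=\max(s,0)$.

\begin{lemma}\label{extension}
Let $\B\subset G$ be an open metric ball whose radius is smaller than the injectivity radius at its centre. Let $y\in\partial\B\cap M'$ and $x=\Psi(y)$, and let $\eta$ be the outer unit normal of $\B$ at $y$. Then $\Psi|_\B$ has a smooth extension $\Psi_0$ to a neighbourhood of $\overline\B$, and $d\Psi_0(y)$ is an isometry. Use it to identify $T_yN'$ with $T_xN$. There is an affine function $\alpha$ satisfying \eqref{alpha} such that:
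\begin{enumerate}
\item[(i)] if $\alpha=0$, then $y\in G$;
\item[(ii)] if $\alpha=2\ip\cdot\eta$, then the derivatives of $\Psi$ and $u$ at $y$ in the direction $v$ are $v-2\ip\eta v_+\eta$ and $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y_0$ is the centre of $\B$, we take $\Psi_0=\exp_{\Psi(y_0)}\circ\,d\Psi(y_0)\circ\exp_{y_0}^{-1}$. Let $i\in I(x)$ and $\xi_i=\xi_i(x)$. On $\overline\B$ near $y$, the function $r_i'$ agrees with the smooth function $f_i=r_i\circ\Psi_0+\text{const}$. So its directional derivative $\rho_i$ at $y$ satisfies
\[
\rho_i(v)=\ip{\xi_i}v\quad\text{when }\ip\eta v<0 .
\]
As $|v|$ is not linear on a half-space, $y\ne z_i'$.

Let $\Xi_i$ be the set in \eqref{firstvar} for $z_i'$ and $y$. Each $\xi\in\Xi_i$ satisfies $\ip{\xi-\xi_i}v\ge0$ on the half-space, so $\xi=\xi_i-a\eta$ with $a\ge0$. Since $|\xi|=1$, we have $a\in\{0,2\ip{\xi_i}\eta\}$. The value $a=0$ occurs, because the minimum in \eqref{firstvar} is attained. If $a_i$ is the largest value that occurs, then
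\[
\rho_i(v)=\ip{\xi_i}v-a_i\ip\eta v_+\quad\text{for all }v.
\]
Let $\psi(v)$ and $\omega(v)$ be the directional derivatives of $\Psi$ and $u$ at $y$. By \eqref{relation},
\begin{equation}\label{blowup}
\ip{\xi_i}{\psi(v)}+\omega(v)=\ip{\xi_i}v-a_i\ip\eta v_+,\qquad i\in I(x).
\end{equation}
Taking $v=\eta$ we get $a_i=\alpha(\xi_i)$, where $\alpha(\xi)=\ip\xi{\eta-\psi(\eta)}-\omega(\eta)$. This function satisfies \eqref{alpha}. Since the $\xi_i$ affinely span, \eqref{blowup} also gives (ii).

Suppose that $\alpha=0$. Then for each $i\in I(x)$ there is only one minimizing geodesic from $z_i'$ to $y$. We check that its end points are not conjugate. For $\tilde y$ near $y$, let $\sigma(\tilde y)\in TN'$ be the image of the vector $f_i(\tilde y)\nabla f_i(\tilde y)$ under the geodesic flow at time $-1$. The map $\sigma$ is smooth. For $\tilde y\in\B$ we have $f_i=r_i'$ near $\tilde y$, so $\sigma(\tilde y)\in T_{z_i'}N'$ and $\exp_{z_i'}\sigma(\tilde y)=\tilde y$. Differentiating this and letting $\tilde y\to y$, we see that $\exp_{z_i'}$ is non-singular at $\sigma(y)$.

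Thus $r_i'$ is smooth near $y$ for all $i\in I(x)$. By \eqref{smoothfn}, so are $\Psi$ and $u$. As $d\Psi(y)=d\Psi_0(y)$ is invertible, \eqref{transfer} gives $y\in G$.
\end{proof}

In case (ii) we say that $\Psi$ \emph{folds} at $y$.

\subsection{Manifolds $N$ and $N'$ are isometric}

\begin{proof}[Proof of Theorem \ref{main}]
\textit{Step 1.} We show that $z_1'\in G$. Let $j\ge2$. The function $r_j-r_1$ is not constant, and it attains its maximum exactly on $\{z_1\}\cup\Gamma_j$. By \eqref{relation} and the surjectivity of $\Psi$, we have $z_j'\ne z_1'$, and $r_j'-r_1'$ attains its maximum exactly on $\Psi^{-1}(\{z_1\}\cup\Gamma_j)$. This set contains $z_1'$ by the triangle inequality.

If $\Psi(z_1')\ne z_1$, then $\Psi(z_1')$ lies in every $\Gamma_j$. All vectors $\xi_j(z_1)$, $j\ge2$, then equal the initial velocity of a minimizing geodesic from $z_1$ to $\Psi(z_1')$. This contradicts Lemma \ref{generic}(a). So $\Psi(z_1')=z_1$ and $u(z_1')=0$.

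Since $z_1\notin C(z_j)$, the set $\Gamma_j$ is not empty. A point $y\in\Psi^{-1}(\Gamma_j)$ differs from $z_1'$ and satisfies $r_j'(y)-r_1'(y)=d'(z_j',z_1')$. So $z_1'$ is an interior point of a minimizing geodesic from $z_j'$, and $r_j'$ is smooth near $z_1'$. By \eqref{smoothfn}, $\Psi$ and $u$ are smooth near $z_1'$. The case $i=1$ of \eqref{relation} gives
\[
|v|=|d\Psi(v)|+du(v),\qquad v\in T_{z_1'}N'.
\]
Replacing $v$ by $-v$, we see that $d\Psi(z_1')$ preserves norms, so $\dim N'\le n$. Also $\dim N'\ge n$, because $\Psi$ is a locally Lipschitz surjection. Thus $\Psi$ is a diffeomorphism near $z_1'$. Every neighbourhood of $z_1$ meets $\Gamma_2$, and \eqref{transfer} gives $z_1'\in G$.

\medskip
\noindent\textit{Step 2.} We show that $G=N'$. Otherwise, by completeness, there is a point $y\notin G$ nearest to $z_1'$. Let $R=r_1'(y)$ and $x=\Psi(y)$. The open ball of radius $R$ about $z_1'$ lies in $G$, so $u=0$ and $r_1'=r_1\circ\Psi$ on its closure. Hence $\Psi$ maps every minimizing geodesic from $z_1'$ to $y$ to a minimizing geodesic from $z_1$ to $x$. Different geodesics have different images, since $d\Psi(z_1')$ is injective.

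Let $\gamma:[0,R]\to N'$ be one of these geodesics. Apply Lemma \ref{extension} to the ball with centre $\gamma(R-\varepsilon)$ and a small radius $\varepsilon$. The normal $\eta=\dot\gamma(R)$ is identified with the terminal velocity of $\Psi\circ\gamma$. By Lemma \ref{generic}(c), and since $y\notin G$, the map $\Psi$ folds at $y$. So its derivative in the direction $\eta$ is $-\eta$, and that of $u$ is zero. Therefore
\[
r_1'(\exp_y(s\eta))=r_1(\exp_x(-s\eta))+o(s)=R-s+o(s),\qquad s\downarrow0 .
\]
By \eqref{firstvar}, a second minimizing geodesic $\tilde\gamma$ from $z_1'$ to $y$ has the terminal velocity $-\eta$. Then
\[
\Psi(\tilde\gamma(R-s))=\Psi(\exp_y(s\eta))=\exp_x(-s\eta+o(s)).
\]
So the geodesics $\Psi\circ\tilde\gamma$ and $\Psi\circ\gamma$ have the same terminal velocity and coincide. This is a contradiction.

\medskip
\noindent\textit{Step 3.} Now $\Psi$ is a local isometry defined on a complete manifold, hence a covering map. Since $r_1'=r_1\circ\Psi$, the point $z_1$ has only one preimage. So $\Psi$ is an isometry. Comparing the minimum points of the two sides of \eqref{relation}, where $u=0$, gives $\Psi(z_i')=z_i$.
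\end{proof}

\subsection{Source regions $M$ and $M'$ are isometric}

\begin{proof}[Proof of Theorem \ref{local}]
Here $\Psi$ is a continuous bijection between $n$-manifolds, hence a homeomorphism. Let $\Phi=\Psi^{-1}$. By Lemma \ref{seed} there is $x\in M\cap\Gamma_2$ near which all $r_i$ are smooth. Since $Z'$ resolves $M'$, we can exchange the roles of the manifolds in \eqref{smoothfn}. So $\Phi$ and $u\circ\Phi$ are smooth near $x$. The differential $d\Phi(x)$ is invertible because $\Psi$ is locally Lipschitz. By \eqref{transfer}, $G\ne\emptyset$.

Let $E$ be as in Lemma \ref{generic}(b). The open set $M_0'=\Phi(M\setminus E)$ is connected and dense in $M'$. Suppose that it is not contained in $G$. Then it contains a boundary point of $G$. Take a point of $G$ very close to this boundary point, and the largest ball around it that lies in $G$. This ball touches the complement of $G$ at some $y\in M_0'$, and Lemma \ref{extension} applies.

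As $\Psi(y)\notin E$, one of the functions $\alpha$ and $\alpha-2\ip\cdot\eta$ vanishes identically. As $y\notin G$, the map $\Psi$ folds at $y$. Since $\Psi$ is Lipschitz near $y$, in normal coordinates we have
\[
\Psi(v)=\psi(v)+o(|v|),\qquad\psi(v)=v-2\ip\eta v_+\eta .
\]
The map $\psi$ preserves norms and omits the direction $\eta$. So the local degree of $\Psi$ at $y$ is zero, which is impossible for a homeomorphism. Hence $M_0'\subset G$.

The continuous map $\Phi$ is thus a local isometry off the negligible set $E$. Approximating short coordinate segments by segments that miss $E$, we see that $\Phi$ is locally $1$-Lipschitz. Then $\Phi(E\cap M)$ is negligible in $M'$, and the same argument shows that $\Psi$ is locally $1$-Lipschitz. By the Myers--Steenrod theorem \cite{MS}, $\Psi$ is a smooth isometry.
\end{proof}

\begin{remark}\label{surfaces}
For $n=2$, Theorems \ref{main} and \ref{local} hold with $k=6$. Lemma \ref{generic} applies, as $k=2n+2$. Proposition \ref{ucp} is immediate: for a dense set of $y$ the polynomial \eqref{qy} vanishes at five distinct points of a circle, and so it is zero. From Lemma \ref{seed} one needs only that all $r_i$ are smooth near a dense subset of $\Gamma_2$, which follows from Fubini's theorem. The last three subsections are unchanged.
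\end{remark}

\section{Application to an inverse problem for the wave equation}\label{sec:wave}

Let $w_{y,s}$ be the solution of
\[
(\partial_t^2-\Delta_g)w_{y,s}=\kappa(y,s)\,\delta_y(x)\delta_s(t)\ \text{ in }N\times\R,\qquad w_{y,s}=0\ \text{ for }t<s,
\]
where $\Delta_g$ is the Laplace--Beltrami operator and $\kappa(y,s)\ne0$. Let $\mathcal T_{y,s}(z)$ be the first time $t$ for which $(z,t)\in\operatorname{supp}w_{y,s}$. Finite speed of propagation and propagation of singularities give $\mathcal T_{y,s}(z)=s+d(y,z)$, see \cite[Section 3]{LS}. Suppose that the clock at $z_i$ has an unknown constant error $\beta_i$. The \emph{catalogue} of a set $\mathcal S\subset N\times\R$ of events is
\[
\big\{(\mathcal T_{y,s}(z_i)+\beta_i)_{i=1}^k;\ (y,s)\in\mathcal S\big\}\subset\R^k .
\]

\begin{proposition}
Let $k=m+2$ and $Z\in\G$. Let $(N',g')$ be a closed manifold with arbitrary receivers $Z'$ and clock errors $\beta_i'$. Suppose that two sets of events, whose locations are dense in $N$ and in $N'$ respectively, have the same catalogue. Then $(N,g)$ and $(N',g')$ are isometric.
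\end{proposition}

\begin{proof}
Subtract the first entry of each vector from the other entries and take the closure. This gives a translate of $\D_Z(N)$ and also a translate of $\D_{Z'}(N')$. So \eqref{data} holds, and Theorem \ref{main} applies.
\end{proof}

\appendix
\section{Counterexamples with fewer receivers}\label{sec:counter}

We prove Theorem \ref{sharp} by adding the same function $u$ to all $r_i$.

\begin{lemma}\label{isdistance}
Let $r=d(\cdot,z)$. Let $g'$ be a smooth metric and $u$ a smooth function on $N$, with $g'=g$ and $u=0$ outside a compact subset of $N\setminus C(z)$. If $|d(r+u)|_{g'}=1$ off $C(z)$, then $d'(\cdot,z)=r+u$.
\end{lemma}

\begin{proof}
The function $f=r+u$ is locally $1$-Lipschitz for $g'$ and $f(z)=0$, so $f\le d'(\cdot,z)$. From every point other than $z$ there starts a curve of unit $g'$-speed along which $f$ decreases at unit rate. So for $0<c<1$ and $x\in N$, the function $f+c\,d'(x,\cdot)$ can attain its minimum only at $z$. This gives $c\,d'(x,z)\le f(x)$. Let $c\to1$.
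\end{proof}

We distinguish the metrics by their curvature. Take normal coordinates at a point $x_0$ and a unit vector $\zeta$. Suppose that the dual metric is changed by
\begin{equation}\label{jet}
T\ip\zeta x^2A+O(|x|^3),
\end{equation}
where $T\in\R$ and $A$ is a symmetric matrix. For a unit vector $v\perp\zeta$, the sectional curvature at $x_0$ of the plane spanned by $\zeta$ and $v$ changes by $T\ip{Av}v$. If the quadratic form of $A$ does not vanish on $\zeta^\perp$, then for large $T$ the new value is not a sectional curvature of $(N,g)$. In that case no neighbourhood of $x_0$ in the new metric is isometric to an open subset of $(N,g)$.

Both parts of the theorem use the following construction. Let $U\ni x_0$ be a small open set whose closure is disjoint from all $C(z_i)$. Suppose that the squares of $\xi_i$, $i\in\mathcal I$, form a basis on $\overline U$, where $|\mathcal I|=m$. For small $p$ the equations
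\[
\ip{h(x,p)(\xi_i+p)}{\xi_i+p}=1,\qquad i\in\mathcal I,
\]
define a smooth positive definite matrix $h(x,p)=I+A_p+O(|p|^2)$. Here $A_p$ is linear in $p$ and $\ip{A_p\xi_i}{\xi_i}=-2\ip p{\xi_i}$. If $u\in C_0^\infty(U)$ is small in $C^1$, let $g_u$ be the metric whose dual is $h(x,du)$ in $U$ and which equals $g$ elsewhere. By Lemma \ref{isdistance}, its distance function from $z_i$ is $r_i+u$ for all $i\in\mathcal I$.

The vectors $\xi_i$, $i\in\mathcal I$, do not lie in a hyperplane $\ip w\xi=a$. Otherwise the non-zero quadratic form $\ip w\xi^2-a^2|\xi|^2$ would vanish at all of them. Now suppose that $\zeta$ is not orthogonal to any $\xi_i(x_0)$, $i\in\mathcal I$. Then the quadratic form of $A_\zeta$ at $x_0$ does not vanish on $\zeta^\perp$. Indeed, otherwise it would equal $\ip\zeta\xi\ip w\xi$ for some $w$, and $\ip w{\xi_i}=-2$ would hold for all $i\in\mathcal I$. If
\begin{equation}\label{ujet}
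u(x)=\tfrac T3\ip\zeta x^3+O(|x|^4),
\end{equation}
then \eqref{jet} holds for $g_u$ with $A=A_\zeta$, and the curvature test applies.

Finally, let $\chi$ be a cut-off function equal to $1$ near the origin. For fixed $T$, the functions $u_\varepsilon=\frac T3\ip\zeta x^3\chi(x/\varepsilon)$ satisfy \eqref{ujet} and tend to zero in $C^2$ as $\varepsilon\to0$.

\begin{proof}[Proof of Theorem \ref{sharp}(i)]
If $k=m$ and the squares of the $\xi_i$ form a basis at some point $x_0$ outside all $C(z_i)$, take $g'=g_{u_\varepsilon}$ with large $T$ and small $\varepsilon$.

Otherwise the squares span nowhere. Near a point $x_0$ where their rank is maximal, there is a smooth field of non-zero symmetric matrices $A(x)$ with $\ip{A\xi_i}{\xi_i}=0$ for all $i$. Choose $\zeta$ so that the quadratic form of $A(x_0)$ does not vanish on $\zeta^\perp$. Add $T\ip\zeta x^2\chi(x/\varepsilon)A(x)$ to the dual metric, with large $T$ and small $\varepsilon$. By Lemma \ref{isdistance} with $u=0$, no $r_i$ changes, and the curvature test applies.
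\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
Let $\mathcal I=\{2,\dots,k\}$. Evaluations at generic points of the sphere are independent on a subspace of $\Q$ as long as their number does not exceed its dimension. So, by Fubini's theorem, almost every $Z$ has the following two properties. First, there is $x_*\in\Gamma_2$, outside all $C(z_i)$, at which the squares of $\xi_i$, $i\in\mathcal I$, form a basis. Second, at each point of a fixed countable dense subset of $N$ and for each $i$, the evaluations at $\xi_1,\dots,\xi_k$ are independent on the space $\{q\in\Q;\ \ip{\nu(q)}{\xi_i}=0\}$. Here we use that this space has dimension $m+n-1\ge k$ and that the evaluation at $\xi_i$ does not vanish on it.

Let $U$ be a neighbourhood of $x_*$ that is the product of an interval and a disc in polar coordinates at $z_1$, and let $\theta$ be the angular coordinate. We take $U$ so small that the construction above applies and $Z$ resolves $U$. This is possible because the $\xi_i(x_*)$ affinely span. The function $r_1+u$ solves the eikonal equation of $g_u$ exactly where
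\[
H(x,du)=0,\qquad H(x,p)=\ip{h(x,p)(\xi_1+p)}{\xi_1+p}-1 .
\]
Write $\xi_1^{\otimes2}=\sum_{i\ge2}c_i\xi_i^{\otimes2}$ and $X=\xi_1-\sum_{i\ge2}c_i\xi_i$. Then $H=2\ip Xp+O(|p|^2)$. Also $q(\xi_1)-\sum_{i\ge2}c_iq(\xi_i)=\ip X{\nu(q)}$ for $q\in\Q$. By the second property, there is $x_0\in U$ at which $X$ is not a multiple of any $\xi_i$. As $n\ge3$, we can choose a unit vector $\zeta\perp X(x_0)$ that is not orthogonal to any $\xi_i(x_0)$. Fix $T$ large enough for the curvature test.

Since $d\theta(X)\ne0$ at $x_0$, there is a short arc $\sigma\subset U$ of the integral curve of $X$ through $x_0$ whose end points $x_\pm$ satisfy $\theta(x_\pm)\notin\{\theta(x_0),\theta(x_*)\}$. Two points do not disconnect a disc of dimension $n-1\ge2$. So there is a connected open set $M\ni x_0,x_*$ with $\overline M\subset U$ and $\theta(x_\pm)\notin\theta(\overline M)$. Choose a compact neighbourhood $P\subset U$ of $\{x_+,x_-\}$ that meets no minimizing geodesic from $z_1$ to $\overline M$.

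Solve $H(x,du)=0$ by the method of characteristics, with the Cauchy data $u_\varepsilon$ on a hypersurface through $x_0$ transversal to $X$. The data tend to zero in $C^2$. So for small $\varepsilon$ a smooth solution exists in a fixed flow box around $\sigma$, and it tends to zero in $C^1$. It vanishes along the characteristics that start outside the support of $u_\varepsilon$, so its support shrinks to the integral curve. It satisfies \eqref{ujet}, because $\ip\zeta{X(x_0)}=0$ implies that $\frac T3\ip\zeta x^3$ solves the equation up to $O(|x|^3)$. Cutting the solution off inside $P$, we obtain $u\in C_0^\infty(U)$ that tends to zero in $C^1$, satisfies \eqref{ujet}, and solves $H(x,du)=0$ outside $P$. Let $g'=g_u$.

It remains to check that $d'(\cdot,z_1)=f$ on $M$, where $f=r_1+u$. As $\varepsilon\to0$, we have $g'\to g$ and $\nabla_{g'}f\to\xi_1$ uniformly. Hence the $g'$-minimizing geodesics from $z_1$ to $\overline M$ avoid $P$ for small $\varepsilon$. So do the descending gradient lines of $f$ from $\overline M$, and these end at $z_1$. Outside $P$ the function $f$ is locally $1$-Lipschitz for $g'$, so the geodesics give $d'(x,z_1)\ge f(x)$ for $x\in M$. The gradient line from $x$ has $g'$-length $f(x)$, which gives the opposite inequality.

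Thus $r_i'=r_i+u$ on $M$ for all $i$. The two maps $\D_Z$ agree on $M$, and $Z$ resolves $M$ for both metrics. By the curvature test at $x_0$, the manifolds $(M,g')$ and $(M,g)$ are not isometric.
\end{proof}

\end{document}
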